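\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Pw}{\mathsf{P}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\hs}{\mathsf{h}_{\f}}
\newcommand{\hb}{h^{\leftarrow}}
\newcommand{\dual}{\hat\eta}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\FF}{\mathcal{F}}
\renewcommand{\d}{\mathrm{d}}

\title[The KPZ equation conditioned on its upper tails]{The KPZ equation conditioned on its upper tails\\ is the KPZ equation run backward}
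\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Start the KPZ equation from the narrow wedge and condition it to be unusually high at $n$ given points at time $T$. We identify the conditional law of the solution $h$ and of the noise $\eta$ throughout the part of spacetime that the deviation lifts. There, $\eta+\partial_{xx}h$ is a white noise up to a vanishing error in total variation. Up to an exponentially small error, $-h$ is an \emph{unconditioned} solution of the KPZ equation, run backward in time from explicit Brownian bridges. The deviation need not be concave, and time may be of unit order or long, including the hyperbolic regime. As consequences, we prove the noise-corridor effect proposed by Lin and Tsai, find the fluctuations around their limit shape, and compute the microscopic cross-section of a corridor. The proof combines an exact time-reversal formula with the Harris inequality.
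\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}
\begin{equation}\label{e.kpz}
\partial_t h=\tfrac12\partial_{xx}h+\tfrac12(\partial_xh)^2+\eta,\qquad (t,x)\in(0,\infty)\times\R,
\end{equation}
driven by spacetime white noise $\eta$, started from the narrow wedge, and conditioned to be unusually high at a time $T$. Lin and Tsai \cite{LT} proved that, under concave $n$-point conditionings of this kind, the rescaled solution has a deterministic limit. Two features of their work call for an explanation. The limit is the entropy solution of the inviscid equation run \emph{backward} in time. Further, in their heuristic picture, the noise creates the deviation by concentrating on a few corridors, which are the shocks of that backward solution.

A limit shape is a law of large numbers. Here we determine the conditional law itself, down to the microscopic scale, and both features follow from it. We work along any sequence of parameters $(N,T)$ with
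\begin{equation}\label{e.scaling}
N\ge1,\qquad T\ge1,\qquad L:=NT\to\infty .
\end{equation}
Time is measured in units of $T$, space in units of $L$, and height in units of $\Lambda:=N^2T$. The hyperbolic regime is $N=1$. For a set $K$ in scaled coordinates, write $K_N:=\{(Tt,Lx):(t,x)\in K\}$. Fix $x_1<\dots<x_n$ and $r_i>-x_i^2/2$, and let
\begin{equation}\label{e.event}
\Ev:=\big\{0\le h(T,Lx_i)-\Lambda r_i\le1,\ i=1,\dots,n\big\}.
\end{equation}
The remaining objects in the main result are defined in Section~\ref{s.defs}. In brief, $\f$ is the terminal limit shape, $\Omega$ is the region where the limit shape exceeds its typical value, $\BB$ is a concatenation of independent Brownian bridges, and $e$ is a piecewise linear function with values in $[0,1]$. Given a white noise $\zeta$, the function $-\hb$ solves the KPZ equation backward in time from $-h(T,\cdot)$, driven by $\zeta$. Nondegeneracy excludes only finitely many hypersurfaces of values $(r_i)$.

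\begin{thm}\label{t.main}
Fix a nondegenerate configuration $(x_i,r_i)_{i=1}^n$ and a compact set $K\subset\Omega$. There exist $c>0$ and, for each $(N,T)$, a coupling of $\PP[\,\cdot\,|\Ev]$ with $\BB$ and a white noise $\zeta$ with the following properties. The process $\BB$ is independent of the values $h(T,Lx_i)$, the noise $\zeta$ is independent of $(h(T,\cdot),\BB)$, and, with probability tending to one under \eqref{e.scaling},
\begin{align}
h(T,Ly)&=\Lambda\f(y)+\sqrt L\,\BB(y)+e(y)&&\text{whenever }(1,y)\in K,\label{e.main.term}\\
\eta&=\zeta-\partial_{xx}h&&\text{on a neighborhood of }K_N\cap\{t<T\},\label{e.main.noise}\\
|h-\hb|&\le \exp(-c\Lambda)&&\text{on }K_N.\label{e.main.h}
\end{align}
\end{thm}

The heights in \eqref{e.main.h} are not rescaled. The theorem therefore turns questions about the conditioned equation in $\Omega$, on any scale, into questions about typical behavior.

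\subsection{SHE, limit shape, bridges}\label{s.defs}
For a white noise $\zeta$, let $Z^\zeta(s,x;t,y)$ be $e^{(t-s)/24}$ times the fundamental solution of the Stochastic Heat Equation (SHE) $\partial_tZ=\frac12\partial_{yy}Z+\zeta Z$. We set $h(t,x):=\log Z^\eta(0,0;t,x)$. This is the Hopf--Cole solution with its drift $-t/24$ removed, so that $\Lambda^{-1}h(Tt,Lx)$ is typically close to $\p(t,x):=-x^2/(2t)$ in every regime. The backward solution is\begin{equation}\label{e.hb}
\hb(t,x):=-\log\int_\R\d y\,Z^\zeta(t,x;T,y)\,e^{-h(T,y)},\qquad 0<t<T,
\end{equation}
with $\hb(T,\cdot):=h(T,\cdot)$.

Call a function $\f$ \textbf{admissible} if $\f-\p(1,\cdot)$ is bounded, continuous, nonnegative, and differentiable at each of its zeros. These zeros form the \textbf{contact set}. The limit shape is given by the backward Hopf--Lax formula
\begin{equation}\label{e.hopflax}
\hs(t,x):=\min_y\psi_{t,x}(y),\qquad \psi_{t,x}(y):=\f(y)+\frac{(x-y)^2}{2(1-t)},
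\end{equation}
and $\YY(t,x)$ denotes the set of minimizers. At $t=1$, put $\hs(1,\cdot):=\f$ and $\YY(1,x):=\{x\}$. Since
\begin{equation}\label{e.square}
\psi_{t,x}(y)-\p(t,x)=\f(y)-\p(1,y)+\frac{(x-ty)^2}{2t(1-t)},
\end{equation}
the lifted region is a union of cones:
\[
\Omega:=\{(t,x)\in(0,1]\times\R:\hs>\p\}=\{(t,x):x/t\text{ is not a contact point}\}.
\]

The function $\f$ in Theorem~\ref{t.main} is the one from \cite{LT}. On each of the $n+1$ intervals cut out by the $x_i$, it is the least concave function that lies above $\p(1,\cdot)$ and takes the value $r_i$ at $x_i$. It is admissible, and need not be concave on $\R$. The configuration is \textbf{nondegenerate} if the contact set has no isolated point. The endpoints of the contact intervals are the \textbf{tangent points}; together with the $x_i$ they are the \textbf{nodes}. Off the contact set, $\f$ is linear between consecutive nodes. On these linear pieces, $\BB$ consists of independent standard Brownian bridges that vanish at the nodes. The function $e$ interpolates linearly between the values $h(T,Lx_i)-\Lambda r_i$ at the $x_i$ and $0$ at the tangent points.

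The reversal does not depend on the form of the conditioning. Let $\GG_\varepsilon$ be the set of continuous functions $F$ such that
\[
\Lambda^{-1}F(Ly)\ge\f(y)-\varepsilon(1+y^2)\ \text{ for all }y,\qquad \Lambda^{-1}F(Ly)\le\f(y)+\varepsilon\ \text{ for }|y|\le1/\varepsilon .
\]

\begin{thm}\label{t.general}
Let $\f$ be admissible and $\kappa\ge1$. For each $(N,T)$, let $\Ev$ be any event determined by $h(T,\cdot)$. Assume that $\PP[\Ev]\ge\exp(-L^\kappa)$ and that $\PP[h(T,\cdot)\in\GG_\varepsilon|\Ev]\to1$ for every $\varepsilon>0$. Then, for each compact $K\subset\Omega$, there are $c>0$ and couplings of $\PP[\,\cdot\,|\Ev]$ with a white noise $\zeta$ independent of $h(T,\cdot)$ such that \eqref{e.main.noise} and \eqref{e.main.h} hold with probability tending to one.
\end{thm}

\subsection{Noise corridors, fluctuations, cross-section}
We return to the setting of Theorem~\ref{t.main}.

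\begin{cor}\label{c.fluct}
The following hold under $\PP[\,\cdot\,|\Ev]$.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item For smooth $\varphi$ with compact support in $\Omega\cap\{t<1\}$,
\[
\frac1L\big\langle\eta,\varphi(\cdot/T,\cdot/L)\big\rangle=\langle-\partial_{xx}\hs,\varphi\rangle+N^{-1/2}G_\varphi+o(1)\quad\text{in probability},
\]
where $G_\varphi$ is a centered Gaussian variable with variance $\|\varphi\|_{2}^2$.
\item In the sense of finite-dimensional distributions in $(t,x)\in\Omega\cap\{t<1\}$ and $z\in\R$,
\[
\frac{h(Tt,Lx+z\sqrt L/N)-\Lambda\hs(t,x)}{\sqrt L}\ \Longrightarrow\ \min_{y\in\YY(t,x)}\Big\{\BB(y)+z\,\frac{x-y}{1-t}\Big\}.
\]
\end{enumerate}
\end{cor}

For concave $\f$, the measure $-\partial_{xx}\hs$ on $\Omega$ lives on the shocks of $\hs$, and its mass per unit time is the jump in slope. Part~(a) is thus the noise-corridor effect, as a statement about the noise itself. For nonconcave $\f$ there is also a diffuse negative part, of density $-1/(1-t)$, in the fan below each convex corner.

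At a generic point of a corridor, $\YY(t,x)=\{y_-<y_+\}$ and the mass is $m:=(y_+-y_-)/(1-t)$. The limit in part~(b) then has its kink at $z=(\BB(y_+)-\BB(y_-))/m$. Hence the corridors have jointly Gaussian displacements of order $\sqrt{T/N}$.

In the hyperbolic regime a corridor has width of order one, and its interior stays random. Let $\rho$ be the two-sided stationary diffusion
\begin{equation}\label{e.cir}
\d\rho(u)=(m+1-\rho(u))\,\d u+\sqrt{2\rho(u)}\,\d\beta(u),
\end{equation}
driven by a Brownian motion $\beta$. Its marginal law is $\mathrm{Gamma}(m+1)$. Define $u(z)$ by $u'(z)=\rho(u(z))$ and $u(0)=0$. With $B$ an independent two-sided Brownian motion, set
\begin{equation}\label{e.soliton}
\mathfrak h_m(z):=-\log\cosh\frac{u(z)}2+\frac12\log\frac{u'(z)}{u'(0)}+\frac{B(z)}{\sqrt2}.
\end{equation}

\begin{thm}\label{t.section}
Let $N=1$. Let $(t,x)\in\Omega$ satisfy $\YY(t,x)=\{y_-<y_+\}$, where neither point is an $x_i$, and put $\theta:=(2x-y_--y_+)/(2(1-t))$. One can couple $\PP[\,\cdot\,|\Ev]$ with $\mathfrak h_m$ and a random point $b$ such that $(b-Tx)/\sqrt T$ is tight and
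\[
\sup_{|z|\le T^{3/5}}\big|h(Tt,b+z)-h(Tt,b)-\theta z-\mathfrak h_m(z)\big|\longrightarrow0\quad\text{in probability}.
\]
\end{thm}

As $m\to\infty$, the process $\mathfrak h_m(z/m)$ tends to $-\log\cosh(z/2)$, the soliton of weak noise theory \cite{KK,MKV,GLT}.

\subsection{Mechanism, ingredients of the proof}
Define the \textbf{dual noise} $\dual:=\eta+\partial_{xx}h$. Substituting it into \eqref{e.kpz} flips the sign of the Laplacian, so formally $-h$ solves the backward equation driven by $\dual$. For Brownian initial data, $\dual$ is known to be a white noise. For the narrow wedge it is not; for instance, its mean is $-1/t$.

We approximate the narrow wedge by Brownian data with steep slopes $\pm a$. Given the terminal profile, the law of $\dual$ is then exactly that of white noise $\zeta$ reweighted by the single factor
\[
\exp\Big(-a^2\int_\R\d y\,Z^\zeta(0,0;T,y)\,e^{-h(T,y)}\Big).
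\]
The integral is a polymer partition function. Paths through the scaled point $(t,x)$ contribute about $\exp(-\Lambda(\hs-\p)(t,x))$ to it, so the factor barely depends on the noise in $\Omega$.

There are two difficulties. First, the factor is far from one, so estimates for white noise need not survive the reweighting. However, the factor is decreasing in $\zeta$ and we only need to transfer upper bounds on partition functions, so the Harris inequality applies. Second, the prefactor $a^2$ diverges. We absorb it into the dual noise at very early times, using a Cameron--Martin identity.

\subsection{Scope}
We make no claim about the law outside $\Omega$ or on its lateral boundary, about times $T\to0$, or about other initial conditions. On $\Omega$, Theorem~\ref{t.main} and Lemma~\ref{l.laplace} give the limit shape predicted in \cite[Conjecture~1.2]{LT} for nonconcave deviations and the hyperbolic regime, under the finer conditioning \eqref{e.event}.

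\subsection{Literature}
The macroscopic picture of upper tails as non-entropic shocks is due to Jensen and Varadhan \cite{Jen,Var}. For the KPZ equation, limit shapes were obtained in \cite{GLT,GH,LT}. For the directed landscape, \cite{DDV} proved a full large deviation principle and \cite{DT} derived limit shapes from it. We use no large deviation principle.

The finer results that we know of concern conditioning at one point. For the KPZ fixed point, exact formulas give the fluctuations near the corridor \cite{LW}, near the conditioned point \cite{LZ}, and at the edge of the cone \cite{LLY}; see \cite{BCT,BT} for exponential last passage percolation. For $n=1$, the limit in Corollary~\ref{c.fluct}(b) along the corridor has the form found in \cite{LW}. The work \cite{GHZ23} proved that the conditioned polymer and geodesic converge to a Brownian bridge. To our knowledge, the conditional spacetime law and the conditional law of the noise had not been identified, even for $n=1$.

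Several ideas in the proof have precedents. That a fluctuation is a reversed relaxation is the principle of Onsager and Machlup \cite{OM}, and the corresponding symmetry of weak noise theory was used in \cite{SM}. Proposition~\ref{p.reversal} extends a change of measure of Rains \cite{Rai} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS} to the level of processes. Its fixed-time consequence is the Gibbs property of the top curve of the KPZ line ensemble \cite{CH,OW}, and our domination of the dual noise is related to the inequality of \cite{GHZ25}. Section~\ref{s.terminal} refines the tangent method of \cite{GH}. Theorem~\ref{t.section} uses the jointly invariant measures of \cite{GRSS} and the description of viscous shocks in \cite{DR,DS}. Microscopic antishocks in the conditioned ASEP were found, for special parameters, in \cite{BS}.

\subsection{Notation}
We write $\Pw$ for the law of white noise, $\q(t,x)$ for the heat kernel, and
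\[
W^\zeta(s,x;t,y):=Z^\zeta(s,x;t,y)/\q(t-s,y-x).
\]
Noises are viewed as elements of $H^{-3}_{\mathrm{loc}}$, and continuous functions carry the locally uniform topology. Constants $C$ may change from line to line and never depend on $N$, $T$ or $a$. We always take $L$ large. An event is \textbf{likely} if its probability tends to one.

\subsection*{Outline}
Section~\ref{s.reversal} proves the reversal formula. Theorem~\ref{t.general} is proved in Section~\ref{s.cones}, Theorem~\ref{t.main} in Section~\ref{s.terminal}, and the consequences in Section~\ref{s.fluct}. Appendix~\ref{s.tools} contains the technical tools.

\section{Time reversal}\label{s.reversal}

\subsection{Known results and tools}
For $a\ge0$, let $\nu_a$ be the $\sigma$-finite law of $v+B(x)-a|x|$, where $B$ is a two-sided Brownian motion and $v$ is distributed according to $e^{-2av}\d v$. We use the following properties.

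\begin{enumerate}[label=(\Alph*),leftmargin=24pt]
\item\label{A} (\cite{AJRS}) The field $W^\zeta$ has a continuous positive version, for which $Z^\zeta$ satisfies the Chapman--Kolmogorov identity. Its law is invariant under translations, shears and time reflection. There is $k<\infty$ such that, for each $t_1<\infty$, the variable
\[
\Xi:=\sup_{0\le s<t\le t_1,\ x,y\in\R}\frac{(W+W^{-1})(s,x;t,y)}{(1+|x|+|y|)^k}
\]
has finite moments of all orders.
\item\label{B} (\cite{ACQ,CG1,CG2}) The law of $W(0,0;t,0)$ has no atoms. For $t\ge1$ and $u\ge0$,
\[
\PP\big[|\log W(0,0;t,0)|>ut^{1/3}\big]\le Ce^{-u^{3/2}/C}.
\]
\item\label{C} (Monotonicity in conditioning, \cite{GH}) Let $\Ev$ be as in \eqref{e.event}, and let $\mathcal A:=\{h(T,w)<g(w)\text{ for some }w\}$ with $g$ continuous. Then
\[
\PP[\mathcal A|\Ev]\cdot\PP[h(T,Lx_i)\le\Lambda r_i\text{ for all }i]\le\PP[\mathcal A].
\]
\item\label{D} (Stationary reversal, \cite{GJ,GuJ,GP}) Start the KPZ equation from $\nu_0$ instead of the narrow wedge, and let $\dual:=\eta+\partial_{xx}h$ on $(0,T)\times\R$. Then $(h(T,\cdot),\dual)$ has law $\nu_0\otimes\Pw$, and
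\begin{equation}\label{e.reconstruct}
e^{-h(t,x)}=\int_\R\d y\,Z^{\dual}(t,x;T,y)\,e^{-h(T,y)},\qquad0\le t<T .
\end{equation}
\end{enumerate}
Appendix~\ref{s.tools} explains how to obtain \ref{C} and \ref{D} in the forms stated, and proves the next two lemmas.

\begin{lem}\label{l.lln}
There is an event $\WW$ with $\Pw[\WW]\ge1-1/L$ on which
\[
|\log W^\zeta(s,x;t,y)|\le CT^{1/3}\log(L+|x|+|y|)\qquad\text{for all }0\le s<t\le T,\ x,y\in\R .
\]
\end{lem}

Call a functional $\Phi$ of white noise \textbf{increasing} if $\Phi(\zeta+\varphi)\ge\Phi(\zeta)$ almost surely for every nonnegative step function $\varphi$. For an open set $O\subset\R^2$, expand $Z^\zeta(s,x;t,y)$ by the Chapman--Kolmogorov identity at the times $(s,t)\cap2^{-j}\mathbb Z$, and restrict all intermediate spacetime points to $O^c$. Call the result $Z^\zeta_{O,j}$. It decreases, as $j\to\infty$, to a limit $Z^\zeta_O$.

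\begin{lem}\label{l.fkg}
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item Bounded increasing functionals are positively correlated under $\Pw$.
\item Both $Z^\zeta_O$ and $Z^\zeta-Z^\zeta_O$ are increasing.
\item The variable $Z_O^\zeta(s,x;t,y)$ depends only on the noise at points that can be reached from $(s,x)$ by a continuous path avoiding $O$.
\end{enumerate}
\end{lem}

\subsection{Reversal for a Brownian wedge}
For integers $a\ge1$, let $\Gamma_{2a}$ be the sum of the first $2a$ terms of a sequence of independent standard exponential variables. Take this sequence, $B$ and $\eta$ independent, and set
\[
Z_0^a(z):=\frac{a^2}{\Gamma_{2a}}e^{B(z)-a|z|},\qquad h^a(t,x):=\log\int_\R\d z\,Z_0^a(z)Z^\eta(0,z;t,x),\qquad\dual^a:=\eta+\partial_{xx}h^a .
\]
The law of $h^a(0,\cdot)$ is proportional to $\exp(-a^2e^{-F(0)})\,\nu_a(\d F)$. Almost surely, $\int Z_0^a\,g\to g(0)$ as $a\to\infty$ for every continuous $g$ of at most exponential growth. By \ref{A}, almost surely,
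\begin{equation}\label{e.alimit}
h^a\to h\text{ locally uniformly on }\{t>0\},\qquad\sup_{a,y}\frac{h(T,y)-h^a(T,y)}{1+|y|}<\infty .
\end{equation}
For the second statement, keep only $|z|\le1$ in the integral defining $h^a$.

\begin{prop}\label{p.reversal}
For every $T>0$, the law of $(h^a(T,\cdot),\dual^a|_{(0,T)\times\R})$ is proportional to
\begin{equation}\label{e.twolayer}
\exp\Big(-a^2\int_\R\d y\,Z^\zeta(0,0;T,y)\,e^{-F(y)}\Big)\,\nu_a(\d F)\,\Pw(\d\zeta),
\end{equation}
and \eqref{e.reconstruct} holds for $(h^a,\dual^a)$.
\end{prop}

\begin{proof}
Write $\langle\cdot\rangle^{\rightarrow}_\nu$ for the integral over $(h,\dual)$ when $(h(0,\cdot),\eta)$ has law $\nu\otimes\Pw$. Write $\langle\cdot\rangle^{\leftarrow}_\nu$ for the integral when $(h(T,\cdot),\dual)$ has law $\nu\otimes\Pw$ and $h$ is defined by \eqref{e.reconstruct}. By \ref{D}, the two agree for $\nu=\nu_0$.

For $R>0$, let $\nu_{a,R}(\d F):=e^{-aF(-R)-aF(R)-a^2R}\nu_0(\d F)$. By the Cameron--Martin theorem, this is the law of $v+B(x)-a\min\{|x|,R\}$ with $v$ distributed according to $e^{-2av}\d v$. Take a bounded continuous function $\Phi$ of $(h,\dual)$ and put $\Phi_a:=\Phi\exp(-a^2e^{-h(0,0)})$. Then
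\begin{equation}\label{e.tilt}
\langle\Phi_a\rangle^{\rightarrow}_{\nu_{a,R}}=\langle\Phi_a\,G^-_RG^+_R\rangle^{\leftarrow}_{\nu_{a,R}},\qquad G_R^\pm:=e^{a(h(T,\pm R)-h(0,\pm R))}.
\end{equation}
As $R\to\infty$, the left side tends to $\langle\Phi_a\rangle^{\rightarrow}_{\nu_a}$ by dominated convergence.

On the right side, \eqref{e.reconstruct} gives
\[
G_R^+=\Big(\int_\R\d y\,Z^{\dual}(0,R;T,y)\,e^{B(R)-B(y)+a\min\{|y|-R,\,0\}}\Big)^a .
\]
This does not depend on $v$. If we replace $|y|$ by $y$, the change tends to zero in every $L^p$, and we obtain the translate by $R$ of a fixed functional $G^+$ of $\dual$ and the increments of $B$. By \ref{A}, $G^+$ has all moments. The same holds for $G^-_R$, with a functional $G^-$ translated by $-R$.

Next, let $V_R:=\int\d v\,e^{-2av}\Phi_a$ be the result of integrating out $v$. We have
\[
|V_R|\le\|\Phi\|_\infty\,\Gamma(2a)\Big(a^2\int_\R\d y\,Z^{\dual}(0,0;T,y)e^{-B(y)}\Big)^{-2a},
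\]
and the bound has all moments by \ref{A}. So $V_R$ converges in every $L^p$ to the corresponding quantity $V_\infty$ for $\nu_a$. Approximate $V_\infty$, $G^-$ and $G^+$ in $L^3$ by functionals of $(\dual,\d B)$ in a bounded spatial window. For large $R$ the three translated windows are disjoint, so the approximations are independent. Hence the right side of \eqref{e.tilt} tends to $\EE[G^-]\,\EE[G^+]\,\langle\Phi_a\rangle^{\leftarrow}_{\nu_a}$. Under the backward measure, $\exp(-a^2e^{-h(0,0)})$ is the factor in \eqref{e.twolayer}. This proves both claims.
\end{proof}

Put $Y(t,x):=a^2Z^{\dual^a}(0,0;t,x)$. Fix $t>0$, and abbreviate $F=h^a(t,\cdot)$ and $Y=Y(t,\cdot)$. On $[-R,R]$ the measure $\nu_a$ agrees with $\nu_{a,R}$. Thus Proposition~\ref{p.reversal}, applied at time $t$, gives the \textbf{Gibbs property}: given $Y$ and the values of $F$ outside a bounded interval, $F$ is a Brownian bridge on that interval reweighted by $\exp(-\int Ye^{-F})$. Moreover, for continuous, piecewise linear, compactly supported $\varphi$ and measurable $\Phi\ge0$, the Cameron--Martin theorem gives
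\begin{equation}\label{e.shift}
\EE\big[\Phi(F)\big]=\EE\Big[\Phi(F+\varphi)\exp\Big(\langle\varphi'',F\rangle-\frac12\int(\varphi')^2+\int(1-e^{-\varphi})Ye^{-F}\Big)\Big].
\end{equation}

\subsection{A bound at early times}
The next lemma removes the divergent prefactor $a^2$. Its error probability is small enough to survive our conditionings.

\begin{lem}\label{l.apex}
There is a constant $C_0$ such that, for all $\ell\in(0,1]$,
\[
\limsup_{a\to\infty}\PP\Big[\int_\R\d x\,Y(\ell^2,x)\,e^{|x|/(2\ell)}>C_0\,\ell^{-2}\Big]\le C_0\,e^{-1/\ell}.
\]
\end{lem}

\begin{proof}
By Brownian scaling, $W(0,\ell z;\ell^2,\ell x)$ has the law, as a process in $(z,x)$, of a constant in $[e^{-1/24},1]$ times $\mathcal TW(0,z;1,x)$. Here $\mathcal T$ is the Ornstein--Uhlenbeck operator that multiplies the $j$th chaos by $\ell^{j/2}$. Since $\mathcal T$ is an averaging operator, Jensen's inequality gives $(\mathcal TW)^{\pm1}\le(1+|z|+|x|)^k\,\mathcal T\Xi$. Nelson's hypercontractive inequality gives $\|\mathcal T\Xi\|_{1+1/\ell}\le\|\Xi\|_2$. Hence, outside an event of probability $e^{-1/\ell}$,
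\[
W(0,z;\ell^2,x)^{\pm1}\le C(1+|z|/\ell+|x|/\ell)^k\qquad\text{for all }z,x.
\]
Then $\ell Z^\eta(0,z;\ell^2,x)$ is at most $Ce^{(3|z|-|x|)/\ell}$, and is at least $C^{-1}e^{-2x^2/\ell^2}$ when $|z|\le\ell$. Integrate against $Z_0^a$ and write $F=h^a(\ell^2,\cdot)$. Outside a further event whose probability vanishes as $a\to\infty$,
\begin{equation}\label{e.apexF}
-C-2x^2/\ell^2\le F(x)+\log\ell\le C-|x|/\ell\qquad\text{for all }x .
\end{equation}

For $j\in\mathbb Z$, let $\varphi_j$ be the trapezoid that equals $1$ on $I_j:=[j\ell,(j+1)\ell]$ and has slopes $\pm1/\ell$. Apply \eqref{e.shift} with $\Phi=1$ and use Markov's inequality. Outside an event of probability $\sum_je^{-(1+j^2)/\ell}\le Ce^{-1/\ell}$, the exponent in \eqref{e.shift} for $\varphi_j$ is at most $(1+j^2)/\ell$ for every $j$. Since $\varphi_j''$ annihilates constants, \eqref{e.apexF} gives $|\langle\varphi_j'',F\rangle|\le C(1+j^2)/\ell$. It follows that $\int_{I_j}Ye^{-F}\le C(1+j^2)/\ell$. By \eqref{e.apexF} again, $\int_{I_j}Y\le C(1+j^2)e^{-|j|}\ell^{-2}$. Multiply by $e^{(|j|+1)/2}$ and sum over $j$.
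\end{proof}

\section{The dual noise in the cones}\label{s.cones}
In this section we prove Theorem~\ref{t.general}.

\subsection{Estimates for white noise}
Let $K'$ be the union of the segments from $(s,x)\in K$ to $(1,y)$, over $y\in\YY(s,x)$. This set is compact, and we claim that $K'\subset\Omega$. If a minimizer $y$ were a contact point, differentiating \eqref{e.square} would give $x=sy$, contrary to $(s,x)\in\Omega$. Also, $y$ remains a minimizer at each point of the segment. So \eqref{e.square} gives $\hs-\p\ge\f(y)-\p(1,y)>0$ along the segment.

Choose relatively open sets $D^-,D\subset(0,1]\times\R$ with compact closures such that $K'\subset D^-$, $\overline{D^-}\subset D$ and $\overline D\subset\Omega$. Let $S:=D\setminus\overline{D^-}$. For a set $O$, let $O^\gamma$ be its closed $\gamma$-neighborhood in $(0,1]\times\R$. There is $c>0$ such that, for all small $\gamma$,
\begin{align}
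\hs(t,z)+\frac{(z-x)^2}{2(t-s)}&\ge4c-C|x|&&\text{for }(t,z)\in D^\gamma,\ 0\le s<t,\ x\in\R,\label{e.gap1}\\
\hs(t,z)+\frac{(z-x)^2}{2(t-s)}&\ge4c+\hs(s,x)&&\text{for }(t,z)\in S^\gamma,\ s<t,\ (s,x)\in K.\label{e.gap2}
\end{align}
The first bound holds because $\hs>\p$ on $\overline D$. For the second, the left side is always at least $\hs(s,x)$, with equality only if $(t,z)\in K'$. The set $S^\gamma$ is disjoint from $K'$, and compactness gives the gap.

For a terminal profile $F$ and an open set $O\subset D$, define
\[
U^\zeta(s,x):=\int_\R\d y\,Z^\zeta(s,x;T,y)e^{-F(y)},\qquad V_O^\zeta(s,x):=\int_\R\d y\,\big(Z^\zeta-Z^\zeta_{O_N}\big)(s,x;T,y)e^{-F(y)} .
\]
Thus $V_O^\zeta$ is the contribution to $U^\zeta$ of paths that visit $O_N$.

\begin{lem}\label{l.laplace}
For each small $\gamma>0$ there is $\varepsilon>0$ such that the following hold for large $L$, all $F\in\GG_\varepsilon$ and all $\zeta\in\WW$.
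\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item For $(t,x)\in D$ with $t<1$, we have $|\Lambda^{-1}\log U^\zeta(Tt,Lx)+\hs(t,x)|\le\gamma$. The terminal points in a set $LJ$ contribute at most
\[
\exp\Lambda\Big(-\hs(t,x)+\gamma-\tfrac12\inf_{y\in J}\big(\psi_{t,x}(y)-\hs(t,x)\big)\Big).
\]
\item For $O\in\{D,S\}$, $s\in[0,1)$ and $x\in\R$,
\[
\Lambda^{-1}\log V^\zeta_O(Ts,Lx)\le\gamma(1+|x|)-\inf\Big\{\hs(t,z)+\frac{(z-x)^2}{2(t-s)}:(t,z)\in O^\gamma,\ t>s\Big\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write the terminal point as $Ly$, with $y=x+g\sqrt{(1-t)/\Lambda}$. The heat kernel becomes the standard Gaussian density in $g$, and $|\log W|\le\varepsilon\Lambda(1+y^2)$. For the lower bound, restrict $g$ to a unit interval around the value that corresponds to a minimizer.

For the upper bounds, note that $t$ is bounded away from zero on $D$, so
\[
y^2+(x-y)^2/(1-t)\le C\big(1+\psi_{t,x}(y)-\hs(t,x)\big).
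\]
Set aside the integrable factor $e^{-\varepsilon g^2/2}$. The rest of the integrand is at most
\[
\exp\Lambda\big(-\psi_{t,x}(y)+C\varepsilon(1+\psi_{t,x}(y)-\hs(t,x))\big),
\]
which gives both bounds for small $\varepsilon$.

(b) It suffices to prove the bound with $Z_{O_N,j}$ in place of $Z_{O_N}$, uniformly in $j$. Decompose according to the first dyadic time at which the path is in $O_N$. This writes the quantity to be bounded as $\int\omega(\d\tau,\d w)\,U^\zeta(\tau,w)$ for a positive measure $\omega$ on $O_N$. The same decomposition gives, for $s<t'\le1$ and $w'\in\R$,
\begin{equation}\label{e.firsthit}
\int_{\tau<Tt'}\omega(\d\tau,\d w)\,Z^\zeta(\tau,w;Tt',w')\le Z^\zeta(Ts,Lx;Tt',w').
\end{equation}
Cover $O\cap\{t<1\}$ by finitely many boxes $Q=[t'-\delta,t')\times[z'-\delta,z'+\delta]$ that meet $O$, with $\delta$ much smaller than $\gamma$. Integrate \eqref{e.firsthit} over $|w'-Lz'|\le2\delta L$. From any point of $Q_N$, the heat kernel gives this interval mass at least $1/2$. Lemma~\ref{l.lln} therefore yields
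\[
\Lambda^{-1}\log\omega(Q_N)\le o(1)(1+|x|)-\min_{|z-z'|\le2\delta}\frac{(z-x)^2}{2(t'-s)} .
\]
Bound $U^\zeta$ on $Q_N\cap O_N$ by part~(a), with $\gamma/2$ in place of $\gamma$. Then use the uniform continuity of $\hs$ and sum over the boxes.
\end{proof}

Fix $\gamma$ small, and then $\varepsilon$ as in the lemma. By \eqref{e.gap1} and \eqref{e.gap2}, for $F\in\GG_\varepsilon$ and $\zeta\in\WW$,
\begin{gather}
V_D^\zeta(s,w)\le e^{-3c\Lambda+CN|w|}\qquad\text{for all }s\in[0,T),\ w\in\R,\label{e.hitD}\\
V_S^\zeta(Ts,Lx)\le e^{-\Lambda(\hs(s,x)+3c)},\quad U^\zeta(Ts,Lx)\ge e^{-\Lambda(\hs(s,x)+c)}\qquad\text{for }(s,x)\in K,\ s<1.\label{e.hitS}
\end{gather}

\subsection{The coupling for finite $a$}\label{s.coupling}
Let $\ell:=L^{-\kappa-1}$, $t_0:=\ell^2$ and $F:=h^a(T,\cdot)$. Let $\FF$ be the $\sigma$-algebra generated by $F$ and by $\dual^a$ on $(0,t_0)\times\R$. The event
\[
\mathcal H:=\Big\{\int_\R\d x\,Y(t_0,x)e^{|x|/(2\ell)}\le C_0\ell^{-2}\Big\}
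\]
belongs to $\FF$. By \eqref{e.twolayer} and the Chapman--Kolmogorov identity, the conditional law $\mu$ of $\dual^a$ on $(t_0,T)\times\R$, given $\FF$, is proportional to $e^{-A_{\rm out}-A_{\rm in}}\,\Pw$, where
\[
A_{\rm out}(\zeta):=\int_\R\d x\,Y(t_0,x)\,(U^\zeta-V^\zeta_D)(t_0,x),\qquad A_{\rm in}(\zeta):=\int_\R\d x\,Y(t_0,x)\,V^\zeta_D(t_0,x).
\]
By Lemma~\ref{l.fkg}, both functionals are increasing, and $A_{\rm out}$ does not depend on the noise in $D_N$. In particular,
\begin{equation}\label{e.dominate}
\mu[\mathcal A]\ge\Pw[\mathcal A]\qquad\text{for every decreasing event }\mathcal A .
\end{equation}

Let $\mu'$ be the probability measure proportional to $e^{-A_{\rm out}}\Pw$. Under $\mu'$, the noise in $D_N$ is exactly white. Since $\mu\ge e^{-A_{\rm in}}\mu'$, Lemma~\ref{l.fkg}(a) gives the key estimate
\begin{equation}\label{e.tv}
\|\mu-\mu'\|_{\rm TV}\le\int(1-e^{-A_{\rm in}})\,\d\mu'\le\int(1-e^{-A_{\rm in}})\,\d\Pw .
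\end{equation}
On $\mathcal H\cap\{F\in\GG_\varepsilon\}$, the right side is at most $L^{-1}+C_0\ell^{-2}e^{-3c\Lambda}\le2/L$. Here we used \eqref{e.hitD} and $CN\le1/(2\ell)$.

Given $\FF$, couple $\dual^a|_{D_N}$ optimally with a white noise on $D_N$. Extend the latter independently to a white noise $\zeta^a$ on $(0,T)\times\R$. Then $\zeta^a$ is independent of $\FF$. Suppose that $\mathcal H\cap\{F\in\GG_\varepsilon\}$ holds. With conditional probability at least $1-4/L$, all of the following hold:
\begin{itemize}[leftmargin=20pt]
\item $\dual^a=\zeta^a$ on $D_N$, by \eqref{e.tv};
\item $\zeta^a\in\WW$;
\item $V_S^{\dual^a}$ satisfies the bound in \eqref{e.hitS} on a fixed countable dense subset of $K\cap\{s<1\}$, by \eqref{e.dominate}.
\end{itemize}
A continuous path from $K_N$ that avoids $S_N$ stays in $D_N$. So, by Lemma~\ref{l.fkg}(c), $U-V_S$ takes the same values for the two noises on this dense set. There, \eqref{e.hitS} gives
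\[
|U^{\dual^a}-U^{\zeta^a}|=|V_S^{\dual^a}-V_S^{\zeta^a}|\le e^{-2c\Lambda}\,U^{\zeta^a}.
\]
By \eqref{e.reconstruct}, $U^{\dual^a}=e^{-h^a}$. Put $h^{a,\leftarrow}:=-\log U^{\zeta^a}$, and let $\mathcal S^a$ be the event that $\dual^a=\zeta^a$ on $D_N\cap\{t<T\}$ and $|h^a-h^{a,\leftarrow}|\le e^{-c\Lambda}$ on $K_N\cap\{t<T\}$. By continuity, we have shown that
\begin{equation}\label{e.success}
\PP[\mathcal S^a|\FF]\ge1-4/L\qquad\text{on }\mathcal H\cap\{F\in\GG_\varepsilon\}.
\end{equation}

\subsection{Completing the proof of Theorem~\ref{t.general}}
Keep $(N,T)$ fixed and let $a\to\infty$. Let $\Ev':=\Ev\cap\{h(T,\cdot)\in\GG_{\varepsilon/2}\}$. By \eqref{e.alimit}, on $\Ev'$ we have $h^a(T,\cdot)\in\GG_\varepsilon$ for all large $a$. Approximate the indicator of $\Ev'$ in $L^1$ by $\Phi(h(T,\cdot))$, with $\Phi$ continuous and $[0,1]$-valued. Integrating \eqref{e.success} against $\Phi(h^a(T,\cdot))$ and using Lemma~\ref{l.apex}, we obtain
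\begin{equation}\label{e.fail}
\limsup_{a\to\infty}\PP[\Ev'\setminus\mathcal S^a]\le(4/L)\,\PP[\Ev']+C_0e^{-1/\ell}=o(\PP[\Ev]).
\end{equation}

By \eqref{e.alimit}, \ref{A} and dominated convergence, $(h^a(T,\cdot),\zeta^a,h^{a,\leftarrow})$ converges in law to $(h(T,\cdot),\zeta,\hb)$. Here $\zeta$ is independent of $h(T,\cdot)$, and the last component is a function on $(0,T)\times\R$. Take a subsequential limit in law of $(\eta,h^a,\zeta^a,h^{a,\leftarrow})$. The law of $\eta$ does not depend on $a$, so this convergence persists after conditioning on $\Ev'$. The event $\mathcal S^a$ is a closed condition on the quadruple, so \eqref{e.fail} passes to the limit. Finally, conditioning on $\Ev$ keeps $\zeta$ independent of $h(T,\cdot)$, and $\PP[\Ev'|\Ev]\to1$. This proves Theorem~\ref{t.general}.\qed

\section{The terminal profile}\label{s.terminal}
We now prove Theorem~\ref{t.main}. It suffices to check the hypotheses of Theorem~\ref{t.general} and to construct a coupling for \eqref{e.main.term}. The two couplings can then be glued, conditionally independently given $h(T,\cdot)$.

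Write $F:=h^a(T,\cdot)$, $Y:=Y(T,\cdot)$, $P(w):=-w^2/(2T)$ and $M:=L^{2/5}$. Note that $M/T^{1/3}\ge L^{1/15}$ and $M=o(\sqrt L)$. Let $\Ev^a$ be the event \eqref{e.event} for $F$. By \ref{B} and \eqref{e.alimit}, its indicator converges almost surely to that of $\Ev$. In this section, limits are taken as $a\to\infty$ and then $L\to\infty$.

We use a standard comparison principle. A Brownian bridge reweighted by $\exp(-\int\d w\,V(w,F(w)))$, possibly with a hard floor, is positively associated and is stochastically increasing in its endpoints. This follows from the FKG and Holley inequalities for Gaussian random walk approximations; compare \cite[Section~2]{CH}.

\subsection{A priori bounds}
We first show that
\begin{equation}\label{e.problow}
\PP[\Ev]\ge e^{-CN^3T}.
\end{equation}
Consider the points $Lx_i$ together with $L(x_1-1)$ and $L(x_n+1)$. By Lemma~\ref{l.lln}, it is likely that $|F-P|\le M$ at these points. So there is a unit cube such that, with probability at least $L^{-n}$, this bound holds and $(F(Lx_i))_i$ lies in the cube. Let $\varphi$ be linear between the $n+2$ points, vanish beyond them, and translate the cube onto the one in \eqref{e.event}. Then $\varphi\ge0$ and its slopes are $O(N)$. On our event the exponent in \eqref{e.shift} is at least $-CN^3T$, and \eqref{e.problow} follows. In particular we may take $\kappa=4$.

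Fix a large constant $R$. We claim that, given $\Ev^a$, it is likely that
\begin{equation}\label{e.apriori}
F\ge P-M\ \text{ and }\ \log Y\le P+M\ \text{ on }[-RL,RL],\qquad F(\pm RL)\le P(RL)+C_1\Lambda,
\end{equation}
where $C_1$ does not depend on $R$. By \ref{C} and Lemma~\ref{l.lln}, it is likely given $\Ev$ that
\begin{equation}\label{e.global}
h(T,w)\ge P(w)-CT^{1/3}\log(L+|w|)\qquad\text{for all }w\in\R .
\end{equation}
This gives the first bound. The third follows from \ref{B} and \eqref{e.problow}.

For the second, use the notation of Section~\ref{s.coupling} and write
\[
Y(w)=\int_\R\d x\,Y(t_0,x)\,Z^{\dual^a}(t_0,x;T,w).
\]
For $\zeta\in\WW$ and $|w|\le RL$ we have $Z^\zeta(t_0,x;T,w)\le e^{P(w)+M/2+|x|/(2\ell)}$. So on $\mathcal H$ the required bound, which is a decreasing event, has $\Pw$-probability at least $1-1/L$. By \eqref{e.dominate}, the same is true of its conditional probability given $\FF$. Finally, $\Ev^a\in\FF$, and $\mathcal H$ is likely given $\Ev^a$ by Lemma~\ref{l.apex} and \eqref{e.problow}.

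\subsection{Upper bounds}
Add the points $x_0:=-R$ and $x_{n+1}:=R$, both with height $\p(1,R)+C_1$. Let $\tilde\f$ be the resulting profile and put $F_\star(w):=\Lambda\tilde\f(w/L)$. For large $R$, we have $\tilde\f=\f$ on $[-R/2,R/2]$. On each interval $[Lx_i,Lx_{i+1}]$, the function $F_\star$ is $C^1$, with $F_\star''=-1/T$ on the contact interval $I_0$, which may be empty, and $F_\star''=0$ elsewhere.

Condition on $Y$ and on the endpoint values of $F$, and assume that they obey the upper bounds in \eqref{e.apriori}. Raise both endpoints to $F_\star+2M+1$ and condition on $F>F_\star+2M$. Both operations increase $F$ stochastically. The weight $\exp(-\int Ye^{-F})$ now lies in $[\frac12,1]$, so dropping it changes probabilities by at most a factor $2$. By the Cameron--Martin theorem, $G:=F-F_\star-2M$ is then a Brownian bridge from $1$ to $1$, reweighted by
\[
\mathbf 1_{\{G>0\}}\exp\Big(-\frac1T\int_IG\Big)
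\]
with $I=I_0$. Shrinking $I$ again increases $G$ stochastically.

First take $I=\emptyset$. The bridge stays positive with probability at least $1/(CL)$, so it is likely that $\sup G\le L^{3/5}$.

Next, let $w_0$ be an endpoint of $I_0$, and let $I\subset I_0$ be the interval of length $T^{2/3}$ adjacent to $w_0$. It exists by nondegeneracy. With probability at least $L^{-C}$, the free bridge is positive everywhere and at most $3T^{1/3}$ on $I$. So the normalizing constant is at least $L^{-C}$. If $G(w_0)>M$, there are two cases. Either $G$ oscillates by $M/2$ on $I$, which has free probability at most $C\exp(-M^2/(CT^{2/3}))$, or the weight is at most $\exp(-M/(2T^{1/3}))$. Both quantities are smaller than any power of $L$. Thus, given $\Ev^a$, it is likely that
\begin{equation}\label{e.upper}
F\le F_\star+2L^{3/5}\ \text{ on }[-RL,RL],\qquad|F-P|\le3M\ \text{ at the tangent points}.
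\end{equation}

\subsection{Completing the proof of Theorem~\ref{t.main}}
Condition on $Y$ and on the values of $F$ at the nodes, and assume that they obey \eqref{e.apriori} and \eqref{e.upper}. The restrictions of $F$ to the linear pieces are then independent reweighted bridges. Each dominates a free bridge, so it is likely that $F\ge F_\star-L^{3/5}$ on these pieces. Letting $a\to\infty$ and using \eqref{e.global} and \eqref{e.upper}, with $R$ arbitrarily large, we get $\PP[h(T,\cdot)\in\GG_\varepsilon|\Ev]\to1$. So Theorem~\ref{t.general} applies.

It remains to prove \eqref{e.main.term}. Whenever a free bridge is likely to stay above $P+2M$, its weight tends to one in probability, and reweighting changes its law by $o(1)$ in total variation. This settles the pieces that join two of the $x_i$.

Now consider a piece $[w_1,w_0]$ with $w_1=Lx_i$ and $w_0$ a tangent point; the other orientation is symmetric. The target law is that of the free bridge from $F(w_1)$ to $P(w_0)$. The law of $F$ lies stochastically between the free bridge ending at $P(w_0)-3M$ and the reweighted bridge ending at $P(w_0)+4M$. It is likely that the free bridge ending at $P(w_0)+4M$ exceeds $P$, at every distance $d$ from $w_0$, by at least
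\[
4M\Big(1-\frac d{w_0-w_1}\Big)+\frac{d^2}{2T}-(1+\sqrt d)\log L\ \ge\ 2M .
\]
So the upper comparison law is also that of a free bridge, up to $o(1)$ in total variation.

Fix a small $\delta>0$. By the last paragraph, $F(w_0-\delta L)$ can be coupled with its target value up to an error $o(\sqrt L)$ in probability. Given a typical such value, $F$ on $[w_1,w_0-\delta L]$ is a free bridge up to $o(1)$ in total variation. Changing the right endpoint of this bridge by $o(\sqrt L)$ changes its law on $[w_1,w_0-2\delta L]$ by $o(1)$ in total variation. Choose $\delta$ so that these shorter intervals cover the relevant part of $K$. Total variation distance is lower semicontinuous under weak convergence, so the estimate passes to the limit $a\to\infty$. This proves \eqref{e.main.term}.\qed

\section{Fluctuations and corridors}\label{s.fluct}

\subsection{Proof of Corollary~\ref{c.fluct}}
(a) Test \eqref{e.main.noise} against $L^{-1}\varphi(\cdot/T,\cdot/L)$. The term with $\zeta$ is Gaussian with variance $\|\varphi\|_2^2/N$. The other term equals $-\iint\Lambda^{-1}h(Tt,Lx)\,\partial_{xx}\varphi\,\d t\,\d x$. It converges to $\langle-\partial_{xx}\hs,\varphi\rangle$ by \eqref{e.main.h} and Lemma~\ref{l.laplace}(a).

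(b) By \eqref{e.main.h} we may replace $h$ by $\hb$. By Lemma~\ref{l.laplace}(a) we may restrict the integral in \eqref{e.hb} to $LJ$, where $J$ is a compact neighborhood of $\YY(t,x)$ disjoint from the contact set. By Lemma~\ref{l.lln} and \eqref{e.main.term}, the quantity of interest is then, up to $o(1)$ in probability,
\[
-\frac1{\sqrt L}\log\int_J\d y\,\exp\Big(-\Lambda\big(\psi_{t,x}(y)-\hs(t,x)\big)-\sqrt L\Big(\BB(y)+z\,\frac{x-y}{1-t}\Big)\Big).
\]
Since $\Lambda/\sqrt L\to\infty$, only points near $\YY(t,x)$ contribute. Since $\psi_{t,x}$ is locally Lipschitz, the first term in the exponent is bounded on an interval of length $1/\Lambda$ around each minimizer. The claim follows from the continuity of $\BB$. The same $\BB$ serves for finitely many $(t,x,z)$ at once.\qed

\subsection{Proof of Theorem~\ref{t.section}}
Put $\lambda_\pm:=(y_\pm-x)/(1-t)=-\f'(y_\pm)$, so that $m=\lambda_+-\lambda_-$. Let $B_\pm$ be independent two-sided Brownian motions with drifts $\lambda_\pm$, and set
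\[
I(w):=\int_{-\infty}^we^{B_+-B_-},\qquad A_-:=B_-,\qquad A_+:=B_-+\log\frac{I}{I(0)} .
\]
We use the following facts from \cite{GRSS}. The process $A_+$ is a Brownian motion with drift $\lambda_+$, and the pair $(A_-,A_+)$ has stationary increments. If both components are evolved by the KPZ equation with the same noise and recentered at the origin, the law of the pair does not change.

\emph{Step 1: reduction to the invariant pair.}
Let $J_\pm:=[T(y_\pm-\delta),T(y_\pm+\delta)]$, where $\delta\to0$ sufficiently slowly. By \eqref{e.main.h} and Lemma~\ref{l.laplace}(a), uniformly for $|z|\le T^{2/3}$,
\begin{equation}\label{e.twoterms}
e^{-h(Tt,Tx+z)}=(1+o(1))\sum_\pm\int_{J_\pm}\d w\,Z^\zeta(Tt,Tx+z;T,w)\,e^{-h(T,w)} .
\end{equation}
Here and below, errors are in probability. Consider the two processes $h(T,Ty_\pm)-h(T,\cdot)$ on $J_\pm$, and the variable
\[
X:=h(T,Ty_-)-h(T,Ty_+)-T\big(\f(y_-)-\f(y_+)\big).
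\]
By \eqref{e.main.term}, up to $o(1)$ in total variation, these are two Brownian motions with drifts $\lambda_\pm$ and a centered Gaussian variable of variance $\sigma^2T$ with $\sigma>0$, all independent. Indeed, only the joint law of $X$ and the increments over the four half-windows has to be compared. After normalization, its mean tends to zero and its covariance tends to the identity.

Resample the increments of $(B_-,B_+)$ to the left of $T(y_-+y_+)/2$. This makes the increments of $A_+$ on $J_+$ independent of the original increments of $A_-$ on $J_-$. It changes them by only $o(1)$, uniformly on $J_+$, because $I$ grows exponentially. So in \eqref{e.twoterms} we may replace the two processes by the increments of $(A_-,A_+)$, taken independent of $X$ and $\zeta$. Define
\[
V_\pm(z):=\int_\R\d w\,Z^\zeta(Tt,Tx+z;T,w)\,e^{A_\pm(w)-A_\pm(Ty_\pm)} .
\]
Complete the square in $w$, and use Lemma~\ref{l.lln} and the fact that $\sup_v(|B(v)|-v^2/(4T))$ is of order $T^{1/3}$. This shows that the part of the integral outside $J_\pm$ is negligible for $|z|\le T^{2/3}$, and that
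\begin{equation}\label{e.V0}
\log V_\pm(0)=-T\frac{(x-y_\pm)^2}{2(1-t)}+o(\sqrt T).
\end{equation}
Hence \eqref{e.twoterms} equals $(1+o(1))\sum_\pm e^{-h(T,Ty_\pm)}V_\pm(z)$.

\emph{Step 2: the position of the corridor.}
Let $\Delta(z)$ be the logarithm of the ratio of the $+$ term to the $-$ term. By invariance, $(\log V_\pm-\log V_\pm(0))$ is again a copy of $(A_-,A_+)$. From now on $B_\pm$ and $I$ refer to this copy, so that $\Delta-\Delta(0)=\log(I/I(0))$. Both $y_\pm$ are minimizers, so \eqref{e.V0} gives $\Delta(0)=X+o(\sqrt T)$, with an error that depends only on $V_\pm$. Up to $o(1)$ in total variation, $\Delta(0)$ is therefore a centered Gaussian variable of variance $\sigma^2T$, independent of $B_\pm$. The function $\Delta$ is strictly increasing with asymptotic slope $m$, so its zero $z_0$ is of order $\sqrt T$. Put $b:=Tx+z_0$.

Since $\log\Delta'=B_+-B_--\Delta+\text{const}$, we have, uniformly for $|z|\le T^{2/3}$,
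\begin{equation}\label{e.profile}
h(Tt,Tx+z)=-\log\cosh\frac{\Delta(z)}2+\frac12\log\Delta'(z)-\frac{B_-(z)+B_+(z)}2+\text{const}+o(1).
\end{equation}
The process $-(B_-+B_+)/2$ is a Brownian motion with drift $\theta$ and variance $1/2$ per unit length, and is independent of $\Delta$.

\emph{Step 3: the law seen from $b$.}
By It\^o's formula, $\varrho:=\Delta'=I'/I$ solves
\[
\d\varrho=\varrho\,(m+1-\varrho)\,\d z+\sqrt2\,\varrho\,\d\beta .
\]
It is a stationary, reversible diffusion with marginal law $\mathrm{Gamma}(m)$. In the clock $u=\Delta(z)-\Delta(0)$ it becomes the diffusion \eqref{e.cir}, run in both directions from a $\mathrm{Gamma}(m)$ value. Its law thus has density $m/\rho(0)$ with respect to the stationary law of $\rho$. Recentering at $z_0$ shifts this clock by the independent Gaussian variable $-\Delta(0)$. The density becomes the average of $m/\rho(u)$ over a Gaussian $u$ of variance $\sigma^2T$, which tends to $1$ in $L^1$ by the ergodic theorem. So $\Delta(z_0+\cdot)$ converges in total variation to the function $u(\cdot)$ in \eqref{e.soliton}. Together with \eqref{e.profile}, this proves the theorem.\qed

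\appendix
\section{Proofs of the tools}\label{s.tools}

\begin{proof}[Derivation of Property~\ref{C}]
Consider the log-gamma polymer on a rectangle. By \cite{OSZ}, the free energies along its last row are among the coordinates of a random array with an explicit density. That density is a product of functions of one coordinate and of factors $\exp(-e^{u-v})$ in two coordinates $u,v$, so it is log-supermodular. The four functions theorem \cite{KR} gives $\PP[\mathcal A_1]\PP[\mathcal A_2]\le\PP[\mathcal A_1\vee\mathcal A_2]\PP[\mathcal A_1\wedge\mathcal A_2]$, where $\vee$ and $\wedge$ act coordinatewise.

Take for $\mathcal A_1$ the discrete version of $\mathcal A\cap\Ev$, with $\mathcal A$ involving finitely many points $w$. Take for $\mathcal A_2$ the discrete version of $\{h(T,Lx_i)\le\Lambda r_i\text{ for all }i\}$. Then $\mathcal A_1\vee\mathcal A_2\subset\Ev$ and $\mathcal A_1\wedge\mathcal A_2\subset\mathcal A$. The centered free energies converge to $h(T,\cdot)$ in the intermediate disorder limit \cite{AKQ,Wu}, and all these events are continuity sets by \ref{B}. Pass to the limit, and then let the points $w$ exhaust the rationals.
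\end{proof}

\begin{proof}[Derivation of Property~\ref{D}]
Start $h$ from $B$ and let $u:=\partial_xh$. The existence \cite{GJ,GuJ} and uniqueness \cite[Section~2]{GP} of energy solutions give three facts.
\begin{enumerate}[label=(\roman*),leftmargin=26pt]
\item Each $u(t,\cdot)$ is a spatial white noise, and $\partial_th=\frac12\partial_{xx}h+\mathcal N[u]+\eta$ in the sense of distributions. Here $\mathcal N[u]$ is the limit of $\frac12((u*\chi_\varepsilon)^2-\|\chi_\varepsilon\|_2^2)$ for spatial mollifiers $\chi_\varepsilon$.
\item In its own filtration, $u(T-\cdot,\cdot)$ solves the same Burgers equation as $u$ with the sign of the nonlinearity reversed, driven by the $x$-derivative of a white noise.
\item A process with these properties is the logarithm of the solution of the SHE driven by its noise, in the normalization of Section~\ref{s.defs}.
\end{enumerate}
Let $\tilde h(s,x):=h(T,0)-h(T-s,x)$. By (i),
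\[
\partial_s\tilde h=\tfrac12\partial_{xx}\tilde h+\mathcal N[\partial_x\tilde h]+\dual(T-s,x).
\]
By (ii), $\dual$ acts as a white noise in the backward filtration on spatial test functions of integral zero. For a general test function $\varphi$, subtract $\varphi_R:=R^{-1}\varphi(\cdot/R)$. The difference is negligible, because $\dual=\eta+\partial_xu$ tested against $\mathbf 1_{[s,t]}\otimes\varphi_R$ tends to zero in $L^2$ as $R\to\infty$. Hence $\dual$ is a white noise independent of $u(T,\cdot)$, and (iii) applied to $\tilde h$ gives \eqref{e.reconstruct}. Adding a Lebesgue-distributed constant to $h$ makes $h(T,0)$ Lebesgue-distributed and independent of $(u(T,\cdot),\dual)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.lln}]
Let $\vartheta:=T^{-1/3}$. For integers $0\le i<j\le T$ and $v,w$, let $\overline W_{ijvw}$ be the average of $W(i,\cdot\,;j,\cdot)$ over $[v,v+1]\times[w,w+1]$. By \ref{A}, its law depends only on $j-i$. Jensen's inequality and \ref{B} give $\EE[\overline W^{-\vartheta}]\le C$. The Chapman--Kolmogorov identity gives $\overline W_{0j00}\le C\,\Xi'\,\Xi''\,W(-1,0;j+1,0)$, where $\Xi'$ and $\Xi''$ are copies of $\Xi$. Hence also $\EE[\overline W^{\vartheta}]\le C$. By Markov's inequality and a union bound, with probability at least $1-1/L$,
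\[
\overline W_{ijvw}^{\,\pm\vartheta}\le(L+|v|+|w|)^C\quad\text{and}\quad\Xi_i\le L^C\quad\text{for all indices},
\]
where $\Xi_i$ is the variable in \ref{A} for the time interval $[i,i+5]$.

This proves the bound when $t-s\le4$. Otherwise, let $i:=\lfloor s\rfloor+2$ and $j:=\lceil t\rceil-2$. Then $W(s,x;t,y)$ is the average of
\[
W(s,x;i,X_i)\,W(i,X_i;j,X_j)\,W(j,X_j;t,y)
\]
over a Brownian bridge $X$ from $(s,x)$ to $(t,y)$. The covariance matrix of $(X_i,X_j)$ has eigenvalues in $[\frac13,2]$. For the lower bound, keep only the unit box that contains the mean. For the upper bound, sum over all boxes, using $\sum_{d\ge0}e^{-d^2/C}(1+d)^p\le(Cp)^{Cp}$ with $p=CT^{1/3}\le CL$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.fkg}]
(a) Condition on the integrals of $\zeta$ over finitely many dyadic boxes. An increasing functional becomes an increasing function of independent Gaussian variables. Apply the Harris inequality, refine and enlarge the family of boxes, and use martingale convergence.

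(b) The function $Z^{\zeta+\varphi}$ solves the SHE with the additional potential $\varphi\ge0$. Its Duhamel series in $\varphi$ has nonnegative terms, so $Z^\zeta$ is increasing. Both $Z_{O,j}^\zeta$ and $Z^\zeta-Z^\zeta_{O,j}$ are integrals of products of values of $Z^\zeta$, so they are increasing, and so are their limits.

(c) The chaos kernels of $Z^\zeta_{O,j}$ are, up to a deterministic factor, the joint densities of a Brownian bridge restricted to the event that it lies outside $O$ at the times $2^{-j}\mathbb Z$. By dominated convergence, the expansions converge in $L^2$ to the one in which the bridge avoids the open set $O$ at all times. The limiting kernels vanish unless all their arguments can be reached as stated.
\end{proof}

\end{document}
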